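# On the Complexity of Ideal Membership in Polycyclic Group Rings

Claude

*Autonomous unpublished manuscript*

**Summary.** Membership in right ideals of polycyclic group rings has been known to be decidable since 1981, and it can be decided by Gröbner bases. We determine its complexity. For a fixed polycyclic-by-finite group the problem is elementary. It is solvable in polynomial time if the group is virtually nilpotent, and it is coNP-hard otherwise. No tower of exponentials of fixed height serves for all groups: for every $m$ there is a metabelian polycyclic group for which the problem is $m$-EXPSPACE-hard. If the group is part of the input, the problem is TOWER-complete. The upper bounds come from an analogue of Hermann's degree bound, valid over every field and over the integers.

## 1 Introduction

Many computations in algebra come down to deciding whether an element lies in a given ideal. For commutative polynomials the cost of this task is well understood. Hermann [He26] bounded the degrees of the cofactors, and Buchberger [Bu65] supplied the method used in practice. Mayr and Meyer [MaMe82, Ma89] showed that the problem is EXPSPACE-complete and that doubly exponential degrees occur. Aschenbrenner [As04] obtained bounds over the integers. Aschenbrenner and Leykin [AsLe09] proved doubly exponential bounds for quadric algebras of solvable type, which include Weyl algebras and enveloping algebras.

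Among group rings, the closest relatives of polynomial rings are those of polycyclic groups. Hall [Ha54] proved that they are Noetherian, and Baumslag, Cannonito and Miller [BaCaMi81] solved their membership problem. Reinert [Re95] developed Gröbner bases for several classes of group rings, among them those of nilpotent groups. Her thesis ends with two tasks: to treat polycyclic groups, and to find complexity bounds. The first was carried out by Madlener and Reinert [MaRe98] and by Lo [Lo98]. All these algorithms terminate by a chain condition, and we know of no earlier complexity bound for nilpotent or polycyclic group rings in general.

The bounds for algebras of solvable type do not apply, because conjugation in a group does not respect degrees. Consider commuting elements $a,b$ and an element $t$ with $t^{-1}at=a^2b$ and $t^{-1}bt=ab$. The polynomial $t^{-n}at^n-1$ lies in the right ideal generated by $a-1$ and $b-1$. Any representation of it contains a path in the grid $\mathbb Z^2$ from $1$ to $t^{-n}at^n$, so it has at least $2^n$ monomials. We shall see that this effect can be iterated, and that it can be iterated only a bounded number of times in a given group.

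Two earlier ideas guide the proofs. Novikov and Yakovenko [NoYa99] bounded chains of commutative ideals that arise by iterating a single map, by counting components one dimension at a time. We do this for modules over non-commutative rings, with the homological grade in place of codimension. From [MaMe82] we take the plan of defining large exponents recursively and then simulating a bounded counter machine. The recursion itself has to be different, since in a group ring all variables are invertible.

Section 2 fixes notation, and Section 3 describes the grade of modules over skew Laurent extensions. Section 4 contains the upper bounds. Sections 5 and 6 contain the lower bounds.

Our main results, for coefficients in $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$, are the following.

- For every polycyclic-by-finite group, membership in right ideals, two-sided ideals and submodules is decidable in time bounded by a tower of exponentials. Its height depends only on the Hirsch length (Corollary 4.6).
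- The problem is in P for virtually nilpotent groups. Right ideal membership is coNP-hard for all other polycyclic-by-finite groups (Corollary 4.6 and Theorem 5.1).
- For every $m\ge0$ there is a metabelian polycyclic group of Hirsch length $5m+14$ with $m$-EXPSPACE-hard right ideal membership problem. The uniform problem is TOWER-complete (Theorem 6.4).

## 2 Basic Definitions

Throughout, $k$ is a field or $\mathbb Z$. In statements about running time it is $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$. Modules are right modules unless stated otherwise.

**Definition 2.1.** A *polycyclic presentation* of $G$ consists of generators $t_1,\dots,t_h$ and relations
$$t_i^{\varepsilon}t_at_i^{-\varepsilon}=w_{i,a,\varepsilon}\qquad(a<i,\ \varepsilon=\pm1),$$
where $w_{i,a,\varepsilon}$ is a group word in $t_1,\dots,t_{i-1}$. Writing $G_i=\langle t_1,\dots,t_i\rangle$, we require every $G_i/G_{i-1}$ to be infinite. The presentation is *nilpotent* if each $w_{i,a,\varepsilon}$ is $t_a$ followed by a word in $t_1,\dots,t_{a-1}$. By $\rho\ge2$ we denote a bound on the lengths of these words.

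Up to numbering, these are the CP- and CNI-systems of [Re95]. Every polycyclic-by-finite group has a subgroup of finite index with a polycyclic presentation, and $h$ is its Hirsch length. For a virtually nilpotent group the presentation can be chosen nilpotent [Se83].

Ring elements are given as sums of monomials $\alpha w$, with the word $w$ written out letter by letter and $\alpha$ in binary.

> **The Membership Problem**
>
> **Given:** A matrix $X$ and a column $u$ over $k[G]$.
>
> **Question:** Does $Xv=u$ have a solution $v$ over $k[G]$?

For matrices with one row this is right ideal membership. In the *uniform* problem, a polycyclic presentation of $G$ is part of the input. We prove upper bounds for arbitrary matrices and lower bounds for one row.

**Definition 2.2.** Let $s\geq2$. A matrix has *size at most $s$* if it has at most $s$ rows and at most $s$ columns, and each entry is a sum of at most $s$ monomials $\alpha w$ with $|w|\le s$. For $k=\mathbb Z$ we also require $|\alpha|\le 2^s$.

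Put $\varphi(y)=y(1+\rho y)^h$ if the presentation is nilpotent, and $\varphi(y)=y\rho^y$ otherwise. Let $\Phi(y)=8y^2\varphi(y)$, and write $\Phi^{[a]}$ for its $a$-fold iterate.

**Lemma 2.3.** *A word of length at most $y$ in $t_1,\dots,t_i$ that represents an element of $G_{i-1}$ can be rewritten as a word of length at most $\varphi(y)$ in $t_1,\dots,t_{i-1}$. This takes time polynomial in $\varphi(y)$ and the length of the presentation.*

**Proof.** The word is a product of at most $y$ conjugates $t_i^et_a^{\pm1}t_i^{-e}$ with $a<i$ and $|e|\le y$. Applying the relations $|e|$ times turns such a conjugate into a word of some length $\ell_a(|e|)\le\rho^{|e|}$. In the nilpotent case $\ell_1(e)=1$ and $\ell_a(e+1)\le\ell_a(e)+\rho\max_{b<a}\ell_b(e)$. Hence $\ell_a(e)\le(1+\rho e)^{a-1}$. q.e.d.

Let $\exp_0(n)=n$ and $\exp_{m+1}(n)=2^{\exp_m(n)}$. The class $m$-EXPSPACE consists of the problems decidable in space $\exp_m(n^{O(1)})$. A function is *elementary* if it is computable in time $\exp_m(n)$ for some fixed $m$. The class TOWER consists of the problems decidable in time $\exp_{e(n)}(n)$ for some elementary function $e$. Completeness for TOWER refers to elementary reductions [Sc16].

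## 3 The Concept of Grade

We need a notion of codimension that is invariant under conjugation. The grade is one, because it is invariant under all ring automorphisms. We first recall its standard properties and then compute it over a skew Laurent extension.

Let $R=k[G_i]$. The *grade* of a finitely generated left or right $R$-module $Y$ is
$$j(Y)=j_R(Y)=\min\{c\mid \operatorname{Ext}^c_R(Y,R)\ne0\},\qquad j(0)=\infty .$$
Fields and $\mathbb Z$ are Auslander regular, and this property passes to skew Laurent extensions [Ek89, LiOy96]. So $R$ is a Noetherian Auslander regular ring of global dimension at most $i+1$. We use only the following consequences [Bj89, Le92].

- **(G1)** If $Y\neq0$, then $j(Y)\le i+1$.
- **(G2)** For every submodule $Y'\subseteq Y$ we have $j(Y)=\min\{j(Y'),j(Y/Y')\}$.
- **(G3)** For every $c$ we have $j(\operatorname{Ext}_R^c(Y,R))\ge c$, with equality if $c=j(Y)$.

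For an arbitrary module $Y$, let $j(Y)$ be the least grade of a finitely generated submodule. Then (G2) remains true.

**Definition 3.1.** Let $Y$ be finitely generated with $j(Y)\ge c$. Then $\lambda_c(Y)$ is the supremum, over all finite chains of submodules of $Y$, of the number of factors of grade exactly $c$.

By (G2), $\lambda_c$ is additive on short exact sequences, and $\lambda_c(Y)=0$ if and only if $j(Y)>c$. In particular $\lambda_{-1}=0$. Twisting a module by an automorphism of $R$ changes neither $j$ nor $\lambda_c$.

Now let $S=k[G_i]$, $R=k[G_{i-1}]$ and $t=t_i$, so that $S=\bigoplus_{e\in\mathbb Z}Rt^e$. If $Y$ is an $R$-subquotient of an $S$-module, then $Yt^e$ is a twist of $Y$.

**Lemma 3.2.** *Assume that all $\lambda_c$ are finite on finitely generated $R$-modules. Let $N$ be a finitely generated $S$-module. Then the following statements are equivalent:*

1. *$j_S(N)\ge c$.*
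2. *$j_R(N)\ge c-1$, and $j_R(N/B')\ge c$ for some finitely generated $R$-submodule $B'\subseteq N$.*

**Proof.** We may assume $N\ne0$. Write $N=S^n/U$, where $U$ is generated by elements of $\bigoplus_{0\le e\le d}R^nt^e$. Let $B$ be the image of this $R$-module in $N$, and let $A=\{a\in B\mid at\in B\}$. We use a module version of the HNN decomposition of Bieri and Strebel [BiSt78]:
$$0\to A\otimes_RS\xrightarrow{\ \partial\ }B\otimes_RS\to N\to0,\qquad \partial(a\otimes1)=a\otimes1-at\otimes t^{-1}. \tag{1}$$
The map $\partial$ is injective, since it keeps the component of highest degree in $t$. In its cokernel we have $xt^e\otimes 1=x\otimes t^e$ for $x\in R^n$ and $0\le e\le d$. So the cokernel is generated by the $n$ basis vectors, and these satisfy the relations $U$. Hence (1) is exact.

Comparing highest and lowest components in (1) gives
$$Bt\cap\sum_{e\le0}Bt^e=At,\qquad Bt^{-1}\cap\sum_{e\ge0}Bt^e=A .$$
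Thus, if a sum of consecutive translates $Bt^e$ is extended by the next translate on the right or on the left, the new factor is a twist of $B/A$ or of $B/At$, respectively. Put
$$c_0=j_R(B)=j_R(N),\qquad c_1=\min\{j_R(B/A),\,j_R(B/At)\}\ge c_0 .$$
Then $j_R(N/B)\ge c_1$. Every finitely generated $B'$ lies in a finite sum of translates, so $j_R(N/B')\le c_1$. It therefore suffices to prove
$$j_S(N)=\min\{c_0+1,\,c_1\}.$$

Write $E(Y)=\operatorname{Ext}_R^{c_0}(Y,R)$. For finitely generated $Y$ we have $\operatorname{Ext}_S^c(Y\otimes_RS,S)=S\otimes_R\operatorname{Ext}^c_R(Y,R)$. Hence (1) yields $j_S(N)\ge c_0$ and an exact sequence
$$0\to \operatorname{Ext}^{c_0}_S(N,S)\to S\otimes_RE(B)\xrightarrow{\ \alpha-\beta\ }S\otimes_RE(A)\to\operatorname{Ext}_S^{c_0+1}(N,S).$$
The map $\alpha$ is induced by $A\subseteq B$ and preserves the degree in $t$. The map $\beta$ is induced by $At\subseteq B$ and lowers the degree by one. In each degree their kernels are twists of $E(B/A)$ and $E(B/At)$, respectively.

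Suppose $c_1>c_0$. Then $\alpha$ and $\beta$ are injective, and in particular $E(A)\ne0$. The image of a non-zero element under $\alpha-\beta$ has non-zero components in at least two degrees. So $\alpha-\beta$ is injective but not surjective, and $j_S(N)=c_0+1$.

Suppose $c_1=c_0$, say $j_R(B/A)=c_0$. The case of $B/At$ is the same up to a twist. Write $\lambda=\lambda_{c_0}$. It is finite on left modules too, by the anti-automorphism $g\mapsto g^{-1}$. The exact sequence
$$0\to E(B/A)\to E(B)\to E(A)\to\operatorname{Ext}_R^{c_0+1}(B/A,R)$$
and (G3) give $\lambda(E(B))>\lambda(E(A))$. The left $R$-linear map $\alpha-\beta$ sends the sum of $T$ consecutive components into the sum of $T+1$ components. For large $T$ we have $T\lambda(E(B))>(T+1)\lambda(E(A))$, so the map is not injective. Hence $j_S(N)=c_0$. q.e.d.

## 4 Upper Bounds

We remove one generator of the group at a time. Section 4.1 turns a system over $k[G_i]$ into an infinite banded system over $k[G_{i-1}]$. Section 4.2 shows where this system may be cut off. Section 4.3 gives the resulting procedure.

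### 4.1 Unrolling a System

Let $S,R,t$ be as above, and let $(X|u)$ be a matrix over $S$ of size at most $s$. Suppose that $X$ has $n$ rows and columns $x_1,\dots,x_m$. Put $F=S^n$, $U=\sum_l x_lS$, $\tau=t^{2s}$ and
$$P=\bigoplus_{0\le e<2s}R^nt^e,\qquad \Gamma=\sum_{l=1}^m\ \sum_{s\le e<3s}x_lt^eR .$$
Then $F=\bigoplus_bP\tau^b$, $\Gamma\subseteq P\oplus P\tau$ and $U=\sum_b\Gamma\tau^b$. For $a\le b$ define the $R$-modules
$$F_{[a,b]}=\bigoplus_{a\le e\le b}P\tau^e,\qquad U_{[a,b]}=\sum_{a\le e<b}\Gamma\tau^e\subseteq F_{[a,b]} .$$
The modules $F_{\le b}$ and $F_{\ge a}$ are defined in the same way. Note that $u\in F_{[-1,0]}$.

For $T\ge s$ let $X_T$ be the matrix over $R$ that expresses the generators $x_lt^{e'}$ of $U_{[-T,T]}$ in the basis $\varepsilon_\nu t^e$ of $F_{[-T,T]}$. Here $\varepsilon_1,\dots,\varepsilon_n$ is the standard basis of $S^n$. Let $u_T$ be the coordinate column of $u$.

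The matrix $(X_T|u_T)$ has at most $6s^2T$ rows and columns. Its monomials have the form $\alpha\, t^{-e}wt^{e'}$, where $\alpha w$ is an original monomial, $|e|\le4sT$ and $|e'|\le3sT$. By Lemma 2.3,
$$(X_T|u_T)\ \text{ has size at most }\ \Phi^{[2]}(T). \tag{2}$$

The cut-off is governed by two ascending chains of $R$-submodules of $P$:
$$V_T=P\cap U_{[0,T]},\qquad W_T=P\cap U_{[-T,0]} .$$
They are analogues of the Wong sequences of a matrix pencil [Wo74]. Let $V$ and $W$ be their unions.

**Lemma 4.1.** *The grades $j_R(V_{T+1}/V_T)$ and $j_R(W_{T+1}/W_T)$ are non-decreasing in $T$.*

**Proof.** We have $U_{[0,T+1]}=\Gamma+U_{[0,T]}\tau$. Suppose $\gamma+y\tau\in P$ with $\gamma\in\Gamma$ and $y\in U_{[0,T]}$. Then $y\tau\in P\tau$, so $y\in V_T$. Hence
$$V_{T+1}=P\cap(\Gamma+V_T\tau).$$
Consequently $V_{T+1}/V_T$ embeds in $(\Gamma+V_T\tau)/(\Gamma+V_{T-1}\tau)$, which is a quotient of a twist of $V_T/V_{T-1}$. Now apply (G2). The second chain is symmetric. q.e.d.

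**Lemma 4.2.** *For $a\le b$ we have*
$$U\cap F_{[a,b]}=W\tau^a+U_{[a,b]}+V\tau^b. \tag{3}$$
*If $T\geq s$, $V=V_{T-1}$ and $W=W_{T-1}$, then the following statements hold:*

1. *$Xv=u$ is solvable over $S$ if and only if $X_Tv'=u_T$ is solvable over $R$.*
2. *The $S$-module of solutions of $Xv=0$ is generated by the solutions that come from $X_Tv'=0$.*

**Proof.** Let $y=\sum_e\gamma_e\tau^e\in F_{[a,b]}$ with $\gamma_e\in\Gamma$. The partial sum over $e\ge b$ lies in $F_{\ge b}$. It also lies in $F_{\le b}$, because $y$ and all other summands do. So it lies in $V\tau^b$. Likewise the partial sum over $e<a$ lies in $W\tau^a$. This proves (3).

By (3) we have $U\cap F_{[-1,0]}\subseteq U_{[-T,T]}$, which gives statement 1.

For statement 2, write a solution as $v=\sum_{a\le e\le b}q_e\tau^e$ with $q_e\in\bigoplus_{s\le f<3s}R^mt^f$, so that $Xq_e\in\Gamma$. Suppose $b-a\ge T$. The element $Xq_b\tau^b=-\sum_{e<b}Xq_e\tau^e$ lies in $W\tau^b=W_{T-1}\tau^b$. Hence there is a solution with the same top component that is supported on $b-T<e\le b$. Subtracting it shortens $v$. So every solution is a sum of translates of solutions supported on $-T<e\le0$. q.e.d.

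### 4.2 The Length of Chains

Define $a_0=1$ and, for $i\ge1$,
$$b_i=(i+1)(a_{i-1}+3)+1,\qquad a_i=b_i+a_{i-1}+3 .$$
Induction gives $a_i\le3(i+2)!-5$.

**Theorem 4.3.** *Let $X$ be a matrix over $k[G_i]$ of size at most $s$. Then the following statements hold:*

1. *If $i\ge1$ and $T=\Phi^{[b_i]}(s)$, then $V=V_{T-1}$ and $W=W_{T-1}$.*
2. *For every $c$, every submodule of $\operatorname{coker}X$ of grade at least $c$ satisfies $\lambda_c\le\Phi^{[a_i]}(s)$.*

**Proof.** We use induction on $i$. For $i=0$ the function $\lambda_0$ is the rank, which is at most $s$. The only other case is $k=\mathbb Z$ and $c=1$. The order of the torsion subgroup of $\operatorname{coker}X$ divides a non-zero minor of $X$. Hence $\lambda_1\le\log_2\bigl(s!\,(s2^s)^s\bigr)\le\Phi(s)$.

Let $i\ge1$ and put $g=\Phi^{[a_{i-1}+2]}$. By the induction hypothesis, all $\lambda_c$ are finite over $R$, so Lemma 3.2 is available. Together with (2), the hypothesis also gives:

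$(*)$ If $T\ge s$ and $Z$ is presented by a submatrix of $X_T$, then every submodule of $Z$ of grade at least $c$ satisfies $\lambda_c\le g(T)$.

*Statement 1.* Put $T_0=s$ and $T_{c+1}=T_c+g(T_c)$. We claim that $j(V_{e+1}/V_e)\ge c$ for all $e\ge T_c$. This is trivial for $c=0$.

Assume the claim for $c$. Then $V_{T_{c+1}+1}/V_{T_c}$ has grade at least $c$, and it embeds in $F_{[0,T_c]}/U_{[0,T_c]}$. By $(*)$, one of the $g(T_c)+1$ factors $V_{e+1}/V_e$ with $T_c\le e\le T_{c+1}$ has grade greater than $c$. By Lemma 4.1, so do all later factors. This proves the claim.

By (G1), a non-zero $R$-module has grade at most $i$. Hence $V=V_{T_{i+1}}$, and in the same way $W=W_{T_{i+1}}$. Since $T_{c+1}\le\Phi^{[a_{i-1}+3]}(T_c)$, we have $T_{i+1}<\Phi^{[b_i]}(s)$.

*Statement 2.* Let $T=\Phi^{[b_i]}(s)$. To each $S$-module $Y$ with $U\subseteq Y\subseteq F$ we attach the following $R$-submodules of $P$:
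$$\begin{aligned}
M(Y)&=Y\cap P,\\
L_b(Y)&=\{x\in P\mid (x\tau^b+F_{[0,b-1]})\cap Y\ne\emptyset\}\qquad(b\ge1),\\
L^+(Y)&=\{x\in P\mid (x+F_{\le-1})\cap Y\ne\emptyset\},\\
L^-(Y)&=\{x\in P\mid (x+F_{\ge1})\cap Y\ne\emptyset\}.
\end{aligned}$$
As $Y\tau=Y$, the modules $L_b(Y)$ ascend and have union $L^+(Y)$. They are eventually constant, since $P$ is Noetherian.

By (3), the modules $L_b(U)$ are all equal to $L^+(U)$. Also by (3), $L^+(U)\tau$ and $L^-(U)$ are the projections of $U\cap F_{[0,1]}=W+\Gamma+V\tau$ to $P\tau$ and to $P$. By statement 1,
$$U\cap F_{[0,1]}=U_{[-T,T]}\cap F_{[0,1]} .$$
Therefore $P/M(U)$ embeds in $\operatorname{coker}X_T$. A twist of $P/L^+(U)$ embeds in the quotient of $\operatorname{coker}X_T$ by the image of $P$, and $P/L^-(U)$ embeds in its quotient by the image of $P\tau$. These two quotients are presented by $X_T$ with some rows deleted. So the bound in $(*)$ holds for submodules of all three modules $P/M(U)$ and $P/L^\pm(U)$.

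Now suppose $j_S(Y/U)\ge c$. By Lemma 3.2 we have $j(M(Y)/M(U))\ge c-1$, and $j_R((Y/U)/B')\ge c$ for some finitely generated $B'$. Choose $b$ such that $B'$ lies in the image of $Y\cap F_{\le b}$. The module
$$\bigl((Y\cap F_{\le b+1})+U\bigr)\big/\bigl((Y\cap F_{\le b})+U\bigr)$$
is a subquotient of $(Y/U)/B'$ and a twist of $L^+(Y)/L^+(U)$. Hence $j(L^+(Y)/L^+(U))\ge c$. By symmetry $j(L^-(Y)/L^-(U))\ge c$.

Consider $S$-modules $U\subseteq Y'\subseteq Y''\subseteq Y$ such that
$$j\bigl(M(Y'')/M(Y')\bigr)\ge c,\qquad j\bigl(L^\pm(Y'')/L^\pm(Y')\bigr)\ge c+1\ \text{ for both signs}. \tag{4}$$
We show that $j_S(Y''/Y')\ge c+1$. Filter $Y''/Y'$ by means of the exhaustive chain
$$F_{[0,0]}\subseteq F_{[0,1]}\subseteq F_{[0,2]}\subseteq\dots\subseteq F_{\ge0}\subseteq F_{\ge-1}\subseteq F_{\ge-2}\subseteq\cdots .$$
Up to twists, the factors are $M(Y'')/M(Y')$, then the modules $L_b(Y'')/L_b(Y')$ for $b\geq1$, and then copies of $L^-(Y'')/L^-(Y')$.

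Each $L_b(Y'')/L_b(Y')$ is a subquotient of $L^+(Y)/L^+(U)$, because $L_b(U)=L^+(U)$. So it has grade at least $c$. For large $b$ it equals $L^+(Y'')/L^+(Y')$. Thus the filtration starts with finitely many finitely generated factors of grade at least $c$, and all further factors have grade at least $c+1$. Lemma 3.2 gives $j_S(Y''/Y')\ge c+1$.

Consequently, in a chain between $U$ and $Y$, every factor of grade $c$ violates (4). It then contributes a factor of grade $c-1$ to the induced chain of the modules $M$, or a factor of grade $c$ to the chain of the $L^+$ or of the $L^-$. Hence
$$\begin{aligned}
\lambda_c(Y/U)&\le\lambda_{c-1}\bigl(M(Y)/M(U)\bigr)+\lambda_c\bigl(L^+(Y)/L^+(U)\bigr)+\lambda_c\bigl(L^-(Y)/L^-(U)\bigr)\\
&\le3g(T)\le\Phi^{[a_i]}(s).
\end{aligned}$$
q.e.d.

### 4.3 The Procedure

> **Procedure: Membership by Unrolling**
>
> **Given:** A polycyclic presentation of $G$, and $(X|u)$ over $k[G]$ of size at most $s$.
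>
> **Find:** A solution of $Xv=u$, if there is one.
>
> **for** $i=h$ **down to** $1$ **do**
>
> &emsp; $T:=\Phi^{[b_i]}(s)$; &ensp; $(X|u):=(X_T|u_T)$; &ensp; $s:=\Phi^{[2]}(T)$
>
> **endfor**
>
> Solve the resulting system over $k$ and substitute back.

**Theorem 4.4.** *The procedure is correct. Let $D=\Phi^{[6(h+2)!]}(s)$, where $s$ is the initial size bound. Then the final system has size at most $D$.*

*If $Xv=u$ is solvable, it has a solution whose entries are combinations of at most $D$ elements $t_h^{e_h}\cdots t_1^{e_1}$ with all $|e_i|\le D$. The solutions of $Xv=0$ are generated by solutions of this form.*

**Proof.** By Lemma 4.2 and Theorem 4.3, each pass preserves solvability, and generators of the new homogeneous solutions give generators of the old ones. The size bound follows from (2) and
$$\sum_{i=1}^h(b_i+2)\le\sum_{i=1}^ha_i\le6(h+2)! .$$
Each final unknown is the coefficient of one element $t_h^{e_h}\cdots t_1^{e_1}$ in one entry of $v$. Here $|e_i|\le3sT\le D$, for the values of $s$ and $T$ in pass $i$. q.e.d.

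**Remark 4.5.** Over a field, $D$ depends neither on the field nor on the coefficients of the system, just as in Hermann's theorem.

**Corollary 4.6.** *Let $G$ be a fixed polycyclic-by-finite group of Hirsch length $h$.*

1. *The membership problem for $k[G]$ is decidable in time $\exp_a(O(n))$ for inputs of length $n$, where $a=O((h+2)!)$ depends only on $h$.*
2. *If $G$ is virtually nilpotent, it is decidable in polynomial time.*
3. *Statements 1 and 2 hold for two-sided ideals, with $2h$ in place of $h$.*

*The uniform problem lies in TOWER. Restricted to nilpotent presentations, it is elementary.*

**Proof.** Linear systems over $\mathbb Z$, $\mathbb Q$ and $\mathbb F_p$ are solvable in polynomial time; for $\mathbb Z$ see [KaBa79]. So the procedure runs in time polynomial in $D$ and the input length. For $y\ge\max\{\rho,5\}$ we have $\Phi(y)\le y^{3h+6}$ if the presentation is nilpotent, and $\Phi(y)\le\exp_2(y)$ otherwise. Accordingly, for $s\ge\max\{\rho,5\}$,
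$$D\le s^{(3h+6)^{6(h+2)!}}\qquad\text{or}\qquad D\le\exp_{12(h+2)!}(s).$$
This proves the uniform statements. It also proves 1 and 2 for groups with a polycyclic, respectively nilpotent, presentation.

If $G'\le G$ has finite index, then $k[G]$ is a free $k[G']$-module of finite rank. Rewriting with respect to a transversal turns a system over $k[G]$ into an equivalent one over $k[G']$, and multiplies the size by a constant. So 1 and 2 hold in general.

Finally, $k[G]$ is a cyclic $k[G\times G]$-module under $x\cdot(g,g')=g^{-1}xg'$, and its submodules are the two-sided ideals. The annihilator of $1$ is generated by the elements $(g,g)-1$, where $g$ runs through generators of $G$. This reduces 3 to right ideal membership in $k[G\times G]$. q.e.d.

## 5 Groups of Exponential Growth

We now show that polynomial time cannot be expected beyond virtually nilpotent groups. The encoding of formulas by roots of unity is due to Plaisted [Pl84]. Distortion was used in a similar way for the subset sum problem by Nikolaev and Ushakov [NiUs18].

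Here and in Section 6 it suffices to treat fields. Indeed, an instance over $\mathbb F_2$ becomes an instance over $\mathbb Z$ when $2$ is added to the generators of the ideal. We write $K$ for the algebraic closure of the field $k$.

**Theorem 5.1.** *If $G$ is polycyclic-by-finite but not virtually nilpotent, then it is coNP-hard to decide whether a given right ideal of $k[G]$ contains $1$.*

**Proof.** *A distorted section.* We follow Wolf [Wo68]. Take a polycyclic presentation of a subgroup of finite index. Let $i$ be minimal such that $G_i$ is not virtually nilpotent, and put $t=t_i$. Let $C$ be a characteristic torsion-free nilpotent subgroup of finite index in $G_{i-1}$.

If all eigenvalues of $t$ on the upper central factors of $C$ were roots of unity, then $C\langle t^e\rangle$ would be nilpotent for some $e\geq1$. This contradicts the choice of $i$. Hence there are subgroups $N\trianglelefteq B\le C$, both normalised by $t$, such that $A=B/N$ is a non-zero free abelian group. We may choose them so that $t$ acts on $A$ by a matrix $\sigma$ whose minimal polynomial is irreducible and not cyclotomic.

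Write $A$ additively. Decompose each $v\in A\otimes\mathbb R$ as $v^++v^0+v^-$, according to the eigenvalues of modulus $>1$, $=1$ and $<1$. Choose a Euclidean norm adapted to the eigenspaces. By Kronecker's theorem some eigenvalue has modulus $>1$.

*Short words.* Let $v\in A$ with $|v|\le2^e$ and $|v^0|\le1$. We claim that a word for an element of $B$ with image $v$ can be computed in time polynomial in $e$.

Choose $J=O(e)$ with $|\sigma^{-J}v^+|\le1$ and $|\sigma^Jv^-|\le1$. For $l=J,\dots,1$, choose $\delta_l\in A$ at bounded distance from $\sigma^{-l}v^+$, and replace $v$ by $v-\sigma^l\delta_l$. After this step $\sigma^{-l}v^+$ is bounded by a constant. So all $\delta_l$ are bounded, and each step changes $v^0$ and $v^-$ by $O(1)$. Then treat $v^-$ in the same way, using $\sigma^{-1}$. The remainder has norm $O(J)$.

Thus the original $v$ is a sum $\sum_{|l|\le J}\sigma^l\delta_l$ with all $|\delta_l|=O(J)$. This gives a word of polynomial length. All arithmetic takes place in a fixed number field.

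*The reduction.* Consider a formula in conjunctive normal form with three literals per clause and $r$ variables. Let $p_1,\dots,p_r$ be the first $r$ primes different from the characteristic, and let $M$ be their product.

Since some eigenvalue lies off the unit circle, Minkowski's theorem gives a fixed $f\in\mathbb Z[x]$ with $f(\sigma)\ne0$ and $|f(\mu)|\le\frac12$ for all eigenvalues $\mu$ on the unit circle. The matrix $f(\sigma)$ is non-singular. Apply it $O(\log M)$ times to a fixed non-zero vector, and divide by the greatest common divisor of the coordinates. We obtain a primitive vector $v\in A$ with $|v^0|\le1/M$ and $|v|\le M^{O(1)}$. Compute words for elements $b_l\in B$ with images $(M/p_l)v$.

Let $I$ be the right ideal generated by

- the elements $g-1$, for $g$ in a fixed finite generating set of $N$;
- the elements $b_l^{p_l}-1$;
- one product of three factors for each clause, with the factor $b_l-1$ for a positive occurrence of variable $l$ and the factor $1+b_l+\dots+b_l^{p_l-1}$ for a negative one.

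The ring $k[G]$ is free over $k[B]$. So $1\in I$ if and only if the images of the generators generate the unit ideal of $k[A]$. By the Nullstellensatz, this means that no character $\chi\colon A\to K^*$ is a common zero.

A common zero gives a satisfying assignment, in which variable $l$ is true if and only if $\chi(b_l)=1$. Conversely, since $v$ is primitive, $\chi(v)$ may be any $M$-th root of unity. By the Chinese remainder theorem, every assignment arises from such a character. So $1\in I$ if and only if the formula is unsatisfiable. q.e.d.

## 6 Towers of Exponentials

Section 6.1 introduces the groups. Section 6.2 shows that short systems of linear equations can define multiplication by powers whose exponents are towers. Section 6.3 uses these powers to simulate counter programs.

It is convenient to read a matrix $X$ as a system of homogeneous equations. There is one unknown vector for each row and one equation for each column. A basis vector $\varepsilon_\nu$ lies in the column span of $X$ if and only if the $\nu$-th unknown vanishes in every solution in every $K[G]$-module. To see this, consider the solution given by the basis vectors in $K\otimes_k\operatorname{coker}X$.

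A *formula* is such a system in which some unknowns are existentially quantified. Different copies of a formula use different quantified unknowns.

### 6.1 The Groups

Fix $m\ge0$, and let $\sigma=\begin{pmatrix}2&1\\1&1\end{pmatrix}$. For $d\geq1$ we have
$$\sigma^d+\sigma^{-d}=\operatorname{tr}(\sigma^d)\cdot 1,\qquad \operatorname{tr}(\sigma^d)\ge2^d. \tag{5}$$

For $1\le i\le m$ let $A_i$ be free abelian on $x_i,z_i$ and primed copies of them. Let $A_{m+1}$ be free abelian on $y_1,y_2,y_3,z_{m+1}$ and primed copies of them. The free abelian group $Q$ on $g_0,\dots,g_m,r_1,r_2,r_3$ acts on $A=A_1\times\dots\times A_{m+1}$ as follows.

- For $1\le i\le m+1$ and each unprimed generator $a$ of $A_i$, the element $g_{i-1}$ acts on $\langle a,a'\rangle$ by $\sigma$.
- For $1\le i\le m$ we have $g_ix_ig_i^{-1}=x_iz_i$ and $g_ix_i'g_i^{-1}=x_i'z_i'$.
- For $\nu=1,2,3$ we have $r_\nu y_\nu r_\nu^{-1}=y_\nu z_{m+1}$ and $r_\nu y_\nu' r_\nu^{-1}=y_\nu' z_{m+1}'$.

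All other pairs of generators commute. These automorphisms of $A$ commute with each other, because the unipotent ones act alike on primed and unprimed generators. The group $H_m=A\rtimes Q$ is metabelian and has a polycyclic presentation with $5m+12$ generators.

If $vx_i=\eta v$ and $vz_i=\zeta v$, then $vg_i$ has the eigenvalues $\eta\zeta$ for $x_i$ and $\zeta$ for $z_i$. The same rule holds for $y_\nu$, $z_{m+1}$ and $r_\nu$.

### 6.2 Defining Large Powers

Let $\pi$ be the characteristic of $k$ if it is positive, and $\pi=1$ otherwise. Put $\Lambda(d)=\pi\operatorname{tr}(\sigma^d)+1$. This number exceeds $2^d$ and is non-zero in $k$. Fix a parameter $n\ge1$.

**Definition 6.1.** For a sequence $\omega=(\omega_1,\dots,\omega_i)$ of roots of unity in $K$, put $d_0=n$ and let $d_l$ be the order of $\omega_l$. The sequence is *admissible* if $d_l$ divides $\Lambda(d_{l-1})$ for $1\le l\le i$.

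Let $\mathcal V$ be a $K[H_m]$-module. For admissible $\omega$ of length $i\le m$ put
$$\mathcal V(\omega)=\{v\in\mathcal V\mid vx_l=v\text{ and }vz_l=\omega_lv\text{ for }1\le l\le i\}.$$
Let $\mathcal V_i$ be the sum of these spaces, which is direct. In particular $\mathcal V_0=\mathcal V$. Each $\mathcal V(\omega)$ is invariant under $A_{i+1}$ and under $g_i^{\pm d_i}$. Let $\theta_i$ be the linear bijection of $\mathcal V_i$ that acts on $\mathcal V(\omega)$ as $g_i^{d_i}$.

For $1\le i\le m+1$ define a subspace $E_i\subseteq\mathcal V_{i-1}$. It consists of the vectors whose component in each $\mathcal V(\omega)$ is fixed by $a^{\Lambda(d_{i-1})}$, for all unprimed generators $a$ of $A_i$. These generators act diagonalisably on $E_i$, since $\Lambda(d_{i-1})\neq0$ in $k$.

Decomposing with respect to $z_i$ splits $E_i$ into summands $E(\omega)$, indexed by the admissible sequences of length $i$. Each summand is invariant under $x_i$ and $g_i$ if $i\le m$, and under all $y_\nu$ and $r_\nu$ if $i=m+1$. For $i\le m$ we have $\mathcal V_i=\{v\in E_i\mid vx_i=v\}$.

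**Lemma 6.2.** *For $0\le i\le m$ there are formulas that express, in every $K[H_m]$-module, the statements*

1. *$v\in\mathcal V_i$ and $v'=\theta_i(v)$;*
2. *$v\in E_{i+1}$.*

*They consist of $O(32^i)$ equations, each of length $O(n)$.*

**Proof.** Call the first formula $\Theta_i(v,v')$. For $\Theta_0$ take the equation $v'=vg_0^n$.

*From $\Theta_i$ to $E_{i+1}$.* For an unprimed generator $a$ of $A_{i+1}$ consider
$$\exists v_1,\dots,v_4:\quad \Theta_i(v,v_1),\quad \Theta_i(v_2,v_1a^\pi),\quad \Theta_i(v_3,v_2),\quad \Theta_i(v_3a^\pi,v_4),\quad v_4a=v .$$
The products $v_1a^\pi$ and $v_3a^\pi$ are named by new unknowns. The first four conditions say that $v\in\mathcal V_i$ and that, on each $\mathcal V(\omega)$ with $d=d_i$,
$$v_4=v\,(g_i^{d}a^\pi g_i^{-d})(g_i^{-d}a^\pi g_i^{d})=v\,a^{\pi\operatorname{tr}(\sigma^d)} .$$
The second equality is (5). The last condition then says that $a^{\Lambda(d)}$ fixes this component. The conjunction over all $a$ defines $E_{i+1}$.

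*From $E_i$ to $\Theta_i$, for $1\le i\le m$.* Let $\Theta_i(v,v')$ state that there are $w$ and $u$ such that $v,v',w,u\in E_i$ and
$$vx_i=v,\qquad v'x_i=v',\qquad w-v=u(x_i-1),\qquad wg_i-w=v'-v. \tag{6}$$
These equations respect the decomposition of $E_i$. So we may work in one summand $E(\omega)$. Put $\zeta=\omega_i$ and $d=d_i$, and write $w_\eta$ for the component of $w$ on which $x_i$ acts as $\eta$.

Suppose that (6) holds. The third equation gives $w_1=v$. The fourth gives
$$w_{\zeta^e}=w_{\zeta^{e-1}}g_i\quad(0<e<d),\qquad w_{\zeta^{d-1}}g_i-w_1=v'-v .$$
Hence $v'=vg_i^d$.

Conversely, let $v\in\mathcal V(\omega)$ and $v'=vg_i^d$. Then (6) holds with
$$w=\sum_{0\le e<d}vg_i^e,\qquad u=\sum_{0<e<d}(\zeta^e-1)^{-1}vg_i^e .$$

The formula $\Theta_i$ contains $4\cdot2\cdot4=32$ copies of $\Theta_{i-1}$ and a bounded number of further equations. q.e.d.

### 6.3 Counter Programs

A *program* has three counters, initially zero, and finitely many states, among them start, accept and reject. Every state $q$ other than accept and reject carries one instruction of the following two kinds.

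- **(I)** Add $1$ to counter $\nu$ and go to $q'$.
- **(D)** If counter $\nu$ is zero, go to $q'$. Otherwise subtract $1$ from it and go to $q''$.

**Lemma 6.3.** *Consider a program that halts and keeps its counters below $\exp_{m+1}(n)$. In time polynomial in $32^m$, $n$ and the length of the program, one can construct a system of equations over $k[H_m]$ with a distinguished unknown $w$. This system forces $w=0$ if and only if the program rejects.*

**Proof.** We use the unknown $w$, an unknown $e_q$ for each state $q$, and auxiliary unknowns $u_q$ and $u_1,u_2,u_3$. By Lemma 6.2 we can require all of them to lie in $E_{m+1}$. We add the equations
$$e_{\rm reject}=0,\qquad wy_\nu=w\quad(\nu=1,2,3),\qquad e_{\rm start}-w=\sum_{\nu}u_\nu(y_\nu-1).$$
For each instruction we add the two equations of its kind:
$$\begin{aligned}
&\text{(I)} & e_qr_\nu&=u_q(y_\nu-1), &(e_qr_\nu-e_{q'})(y_\nu-1)&=0,\\
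&\text{(D)} & e_q-e_{q'}&=u_q(y_\nu-1), &(e_q-e_{q''}r_\nu)(y_\nu-1)&=0 .
\end{aligned}$$
In each pair, the first equation is a condition on the part fixed by $y_\nu$. The second is a condition on the complementary part. For $\mathbf c=(c_1,c_2,c_3)$ write $r^{\mathbf c}=r_1^{c_1}r_2^{c_2}r_3^{c_3}$.

*Suppose that the program rejects.* Take any solution and project it to a summand $E(\omega)$. Put $\zeta=\omega_{m+1}$ and $d=d_{m+1}$. For $\mathbf c\in\{0,\dots,d-1\}^3$ let $e_q[\mathbf c]$ be the component of $e_q$ on which each $y_\nu$ acts as $\zeta^{c_\nu}$. Then $e_{\rm start}[\mathbf 0]=w$.

As long as all counters stay below $d$, every configuration $(q,\mathbf c)$ of the run satisfies $e_q[\mathbf c]=wr^{\mathbf c}$. For an increment this follows from the second equation of (I). For a successful zero test it follows from the first equation of (D), and for a decrement from the second.

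If a counter is about to reach $d$, then $e_q[\mathbf c]r_\nu$ is a component of $e_qr_\nu$ fixed by $y_\nu$. It vanishes by the first equation of (I). If this never happens, the run reaches the state reject, and $e_{\rm reject}=0$. In both cases $wr^{\mathbf c}=0$ for some $\mathbf c$. So $w=0$ in every summand.

*Suppose that the program accepts.* Choose each $\omega_l$ of order exactly $d_l=\Lambda(d_{l-1})$. Then $d=d_{m+1}\ge\exp_{m+1}(n)$. Consider the character of $A$ that sends each $z_l$ to $\omega_l$ and all other generators to $1$. Let $\mathcal V$ be the $K[H_m]$-module induced from this character, with generating vector $v\ne0$. The vectors $vr^{\mathbf c}$ lie in $E_{m+1}$, and $y_\nu$ acts on them as $\omega_{m+1}^{c_\nu}$.

Let $\mathcal C$ be the set of configurations from which the program reaches accept while all counters stay below $d$. Put
$$w=v,\qquad e_q=\sum_{(q,\mathbf c)\in\mathcal C}vr^{\mathbf c}.$$
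A vector $vr^{\mathbf c}$ lies in $E_{m+1}(y_\nu-1)$ if $0<c_\nu<d$. It is annihilated by $y_\nu-1$ if $c_\nu\in\{0,d\}$. The equations can now be checked term by term.

- For (I), all terms of $e_qr_\nu$ have $0<c_\nu<d$, and all terms of $e_qr_\nu-e_{q'}$ have $c_\nu=0$.
- For (D), all terms of $e_q-e_{q'}$ have $0<c_\nu<d$, and all terms of $e_q-e_{q''}r_\nu$ have $c_\nu\in\{0,d\}$.
- We have $e_{\rm reject}=0$. Since $({\rm start},\mathbf 0)\in\mathcal C$, every term of $e_{\rm start}-w$ has $0<c_\nu<d$ for some $\nu$.

So suitable auxiliary vectors exist, and we obtain a solution with $w\ne0$. q.e.d.

**Theorem 6.4.** *Let $k$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$.*

1. *For every $m\ge0$, right ideal membership in $k[H_m\times\mathbb Z^2]$ is $m$-EXPSPACE-hard under polynomial time reductions.*
2. *The uniform right ideal membership problem for polycyclic groups is TOWER-complete. This remains true for metabelian polycyclic groups.*

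**Proof.** A Turing machine working in space $\ell$ is simulated by a program with counters bounded by $2^{O(\ell)}$ [FiMeRo68]. Two counters hold the halves of the tape, and the third is used for arithmetic. The input word is loaded by a linear number of instructions. Hence Lemma 6.3 reduces every problem in $m$-EXPSPACE, a class closed under complement, to the membership problem for matrices over $k[H_m]$.

It remains to pass to one row. Let $(X|u)$ have $N$ rows, let $a,b$ generate $\mathbb Z^2$, and put $\xi=a-1$ and $\eta=b-1$. Let $J$ be the ideal generated by the monomials of degree $N$ in $\xi$ and $\eta$. Modulo $J$, the elements
$$\mu_\nu=\xi^{\nu-1}\eta^{N-\nu}\qquad(1\le\nu\le N)$$
form a basis of a free $k[H_m]$-module on which $a$ and $b$ act trivially. Let $I$ be the right ideal generated by $J$ and by the elements $\sum_\nu\mu_\nu X_{\nu l}$, one for each column $l$. Then $Xv=u$ is solvable if and only if $\sum_\nu\mu_\nu u_\nu\in I$. The new instance has polynomial length. This proves statement 1.

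For statement 2, consider a problem decidable in time $\exp_{e(n)}(n)$ with $e$ elementary. On an input of length $n$, apply the reduction with $m=e(n)$. It takes time polynomial in $32^m$ and $n$, which is elementary. The upper bound is Corollary 4.6. q.e.d.

**Corollary 6.5.** *For $m\ge2$, right ideal membership in $k[H_m\times\mathbb Z^2]$ is not decidable in time $\exp_{m-1}(n^{O(1)})$. The lengths of the words needed in the cofactors are not bounded by $\exp_{m-2}(n^{O(1)})$.*

**Proof.** The first statement follows from Theorem 6.4 and the space hierarchy theorem. The word problem of $H_m\times\mathbb Z^2$ is solvable in polynomial time, since the group embeds in some $GL_N(\mathbb Z)$. If the second bound held, linear algebra on a ball of that radius would decide membership in time $\exp_{m-1}(n^{O(1)})$. q.e.d.

## 7 Concluding Remarks

Virtually nilpotent group rings behave like polynomial rings in a fixed number of variables. All bounds in Section 4 are iterates of a single function, and for these groups that function is a polynomial. With exponential distortion the iterates become towers. By Section 6 this is not a defect of the method: no membership algorithm for all polycyclic groups runs in elementary time. In particular this applies to completion followed by reduction, whatever ordering and strategy are used.

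Three questions remain open.

- For Hirsch length $h$, the necessary height of the tower lies between $h/5-O(1)$ and $O((h+2)!)$. Is it linear in $h$?
- The uniform problem for nilpotent presentations is elementary. Is it in EXPSPACE, as in the commutative case?
- Our lower bounds concern one-sided ideals. Is the uniform problem for two-sided ideals also non-elementary?
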